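\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newcommand{\I}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Truncated Laplacians]{Truncated Laplacians:\\ sharp Liouville theorem, classification of solutions\\ and fractional symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\PP_k^+u$ be the sum of the $k$ largest eigenvalues of $D^2u$, with $2\le k<N$. We prove that $\PP_k^+u+u^p=0$ has no positive solution in $\R^N$ for $1<p<\frac{k+2}{k-2}$, and that at the critical exponent every positive solution is radial and explicit. No symmetry, boundedness or decay is assumed. This answers a question of Birindelli, Galise and Leoni.\\
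For the fractional truncated Laplacians of order $2s$ we prove that interior H\"older estimates hold if, and only if, $s>\frac12$. For the operator that acts on $k$-planes, the Liouville exponent of bounded solutions tends to $\frac{k+2}{k-2}$ as $s\to1^-$. The classification, however, fails: for $s>\frac12$ close to $\frac12$ the critical equation has large families of nonradial solutions.
\end{abstract}

\maketitle

\section{Introduction}

The Lane--Emden equation $\Delta u+u^p=0$ in $\R^N$ has two critical exponents. Positive supersolutions exist only above the Serrin exponent $\frac N{N-2}$, as one sees by comparison with the fundamental solution. The theory of solutions is deeper. Gidas and Spruck \cite{GS} proved that there are none below $\frac{N+2}{N-2}$, and Caffarelli, Gidas and Spruck \cite{CGS} classified them at that exponent. Their proofs use integration by parts or the Kelvin transform. In this paper we obtain both theorems for a family of very degenerate operators that are neither in divergence form nor conformally invariant, and we examine what remains true for their nonlocal versions.

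The operators are the truncated Laplacians
\begin{equation}\label{Pk}
\PP_k^+u=\sum_{i=N-k+1}^N\lambda_i(D^2u)=\max_{\dim V=k}\operatorname{tr}(D^2u|_V),
\end{equation}
where $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues. Two fractional counterparts were introduced by Birindelli, Galise and Topp \cite{BGT}. For $s\in(0,1)$, a unit vector $\xi$ and a $k$-dimensional subspace $V$, let
$$
\I_\xi u(x)=C_{1,s}\,\mathrm{P.V.}\!\int_\R\frac{u(x+t\xi)-u(x)}{|t|^{1+2s}}\,dt,\qquad
\JJ_Vu(x)=C_{k,s}\,\mathrm{P.V.}\!\int_V\frac{u(x+z)-u(x)}{|z|^{k+2s}}\,dz,
$$
where $C_{k,s}$ is the constant of the fractional Laplacian in $\R^k$. Then $\I_k^+u$ is the maximum of $\sum_{i=1}^k\I_{\xi_i}u$ over orthonormal sets, and $\JJ_k^+u=\max_V\JJ_Vu$. Taking minima gives $\I_k^-$ and $\JJ_k^-$.

\medskip

For supersolutions, $\PP_k^+$ and $\JJ_k^+$ have the Serrin exponents of dimension $k$, namely $\frac k{k-2}$ and $\frac k{k-2s}$; see \cite{BGL,BGT}. Concerning solutions of
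\begin{equation}\label{LE}
\PP_k^+u+u^p=0,\qquad u\ge0,
\end{equation}
in $\R^N$, Birindelli, Galise and Leoni \cite{BGL} excluded radial ones for $\frac k{k-2}<p<\frac{k+2}{k-2}$ and left the nonradial case open. Our main results, Theorems \ref{sub} and \ref{crit}, settle this question and the critical case. For $2\le k<N$, $p>1$ and arbitrary continuous viscosity solutions in $\R^N$:
\begin{itemize}
\item if $(k-2)p<k+2$, the only solution of \eqref{LE} is $u\equiv0$;
\item if $(k-2)p=k+2$, every nontrivial solution is, up to translation and scaling,
$$\Big(1+\frac{|x|^2}{k(k-2)}\Big)^{-\frac{k-2}2}.$$
\end{itemize}

The difficulty is that the maximizing subspace in \eqref{Pk} changes from point to point. On a fixed $k$-plane, $u$ is a priori only a supersolution, and in this range supersolutions do exist. Our approach is to write $u=\phi(z)$, where $\phi$ is a radial solution in dimension $k$, and to prove that $z$ is $1$-Lipschitz. At a maximum point of $u$ this places the radial solution below $u$, with contact, and then the two must coincide.

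Sharp gradient comparison with one-dimensional models goes back to the work of Kr\"oger \cite{Kr} and Bakry--Qian \cite{BQ} on eigenfunctions. We use it in the two-point form of Ishii--Lions \cite{IL} and Andrews--Clutterbuck \cite{AC}. The degeneracy is handled by Lemma \ref{matrix}, which trades an arbitrary maximizing subspace at one point for a subspace containing the direction to the other point. Boundedness is removed by rescaling, as in \cite{PQS}. At the critical exponent we follow the outline of the proofs of Schoen's Harnack inequality (see \cite{LZ,Z}), with the gradient comparison in place of moving spheres or integral identities. For the $k$-Hessian operators, which have a divergence structure, the corresponding gap was closed recently in \cite{DFGQ}.

\medskip

For the fractional operators we prove three results. First, when $k<N$, interior H\"older estimates hold exactly for $s>\frac12$, and every exponent below $2s-1$ is allowed (Theorem \ref{holder} and Remark \ref{sharp}). A H\"older estimate for the Dirichlet problem with $k=1$ is in \cite{BGS}. Second, the least exponent $p$ for which
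\begin{equation}\label{FLE}
\JJ_k^+u+u^p=0\quad\text{in }\R^N
\end{equation}
has a bounded positive solution tends to $\frac{k+2}{k-2}$ as $s\to1^-$ (Theorem \ref{limit}).

Third, and in contrast with both $\PP_k^+$ and the fractional Laplacian, critical solutions of \eqref{FLE} need not be radial. Given finitely many hyperplanes through the origin, for $s>\frac12$ close to $\frac12$ there is a solution with $p=\frac{k+2s}{k-2s}$ that has a ridge along each of them (Theorem \ref{breaking}). We do not decide whether, for a fixed $s<1$, equation \eqref{FLE} has positive solutions with $p<\frac{k+2s}{k-2s}$.

\medskip

Section \ref{secpre} contains the minimum principles and the two-point lemma. The gradient comparison is proved in Section \ref{secgrad}, and the theorems on $\PP_k^+$ in Section \ref{secliou}. Section \ref{secfrac} deals with the fractional operators. Two integral estimates are left to the Appendix.

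\section{Preliminaries and two-point estimates}\label{secpre}

Unless otherwise stated, $2\le k<N$, $p>1$, and solutions are continuous viscosity solutions. A \emph{plane} is an affine subspace of dimension $k$. We write $\PP(X)$ for the sum of the $k$ largest eigenvalues of a symmetric matrix $X$. This function is monotone and $\PP(X+tI)=\PP(X)+kt$, so the comparison principle holds for $\PP(D^2u)=0$ in bounded domains \cite{CIL}. Equation \eqref{LE} is invariant under the scaling
$$u_\lambda(x):=\lambda\,u\big(\lambda^{\frac{p-1}2}x\big),\qquad\lambda>0,$$
and we use the same notation for functions of one variable.

\begin{lema}\label{planes}
\begin{itemize}
\item[(a)] If $\PP(D^2u)+f\le0$ with $f$ continuous, then the restriction of $u$ to any plane satisfies $\Delta u+f\le0$.
\item[(b)] Let $\Omega$ be a convex open set containing $y$, or let $\Omega=B_R(y)\setminus\{y\}$ with $R\le\infty$. A continuous function $w\ge0$ in $\Omega$ that is superharmonic on every plane through $y$ is either positive or identically zero.
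\item[(c)] Let $k\ge3$, $u\ge0$ and $\PP(D^2u)\le0$ in $\R^N$. If $u\ge m$ on $\partial B_r(y)$, then
$$u(x)\ge m\min\big\{1,(r/|x-y|)^{k-2}\big\}\quad\text{in }\R^N.$$
\end{itemize}
\end{lema}

\begin{proof}
Part (a) is a case of the restriction theorem of \cite{HL}. Let $\varphi$ touch $u|_V$ strictly from below at a point of the plane $V$, and let $\pi_V$ be the orthogonal projection. Then $u-\varphi\circ\pi_V+\eps^{-1}\dist(\cdot,V)^2$ has local minima converging to that point as $\eps\to0$, and the last term does not contribute to the trace of the Hessian along $V$.

Since $k\ge2$, any two points lie on a common plane through $y$, and this plane meets $\Omega$ in a connected set. So (b) is the classical strong minimum principle. Part (c) is the comparison with the fundamental solution on each plane through $y$.
\end{proof}

In particular, nontrivial solutions of \eqref{LE} in $\R^N$ are positive.

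We use the theorem on sums \cite[Theorem 3.2]{CIL} in the following form. Let $z$ be continuous, let $\omega$ and $\chi$ be of class $C^2$, and suppose that $z(x)-z(y)-\omega(|x-y|)-\chi(x)$ has a local maximum at a pair $x\ne y$. Put $d=|x-y|$ and $e=(x-y)/d$, let $\pi$ be the projection onto $e^\perp$, and assume $\omega'(d)>0\ge\omega''(d)$. Then there are symmetric matrices $X,Y$ such that
$$
\big(\omega'(d)e+\nabla\chi(x),\,X+D^2\chi(x)\big)\in\overline J^{2,+}z(x),\qquad(\omega'(d)e,Y)\in\overline J^{2,-}z(y),
$$
\begin{equation}\label{XY}
\langle X\xi,\xi\rangle-\langle Y\eta,\eta\rangle\le\frac1\delta|\pi(\xi-\eta)|^2-\sigma\langle\xi-\eta,e\rangle^2\qquad\forall\,\xi,\eta\in\R^N.
\end{equation}
Here $\delta>0$ and $\sigma\ge0$ can be taken arbitrarily close to $d/\omega'(d)$ and $-\omega''(d)$ respectively.

\begin{lema}\label{matrix}
Assume \eqref{XY}. Let $\ell>0$ and $a\ge-1/\ell$ satisfy
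$$\PP(a\,e\otimes e-Y)\ge a-\frac{k-1}\ell.$$
Then, for every $b\in\R$,
$$\PP(b\,e\otimes e-X)\ge b-\frac{k-1}{\ell+\delta}+\sigma.$$
\end{lema}

\begin{proof}
By \eqref{XY} with $\xi=0$, the infimum
$$\langle\tilde Y\eta,\eta\rangle:=\inf_{t\in\R}\langle Y(\eta+te),\eta+te\rangle$$
is finite. It therefore defines a symmetric matrix $\tilde Y\le Y$ with $\tilde Ye=0$. Let $\kappa_1\le\dots\le\kappa_{N-1}$ be the eigenvalues of $\tilde Y$ on $e^\perp$, with orthonormal eigenvectors $\eta_i$. The hypothesis gives
$$
\max\Big\{a-\sum_{i<k}\kappa_i,\ -\sum_{i\le k}\kappa_i\Big\}=\PP(a\,e\otimes e-\tilde Y)\ge a-\frac{k-1}\ell .
$$
If the maximum is the second entry, then $\sum_{i\le k}\kappa_i\le k/\ell$, because $a\ge-1/\ell$. Since the $\kappa_i$ are ordered, in both cases we get $\sum_{i<k}\kappa_i\le(k-1)/\ell$.

Let $\theta=1+\delta/\ell$. Take $\xi=\theta\eta_i$ and $\eta=\eta_i+te$ in \eqref{XY}, drop the last term and minimize in $t$. This yields
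$$
\theta^2\sum_{i<k}\langle X\eta_i,\eta_i\rangle\le\sum_{i<k}\Big(\kappa_i+\frac\delta{\ell^2}\Big)\le\frac{(k-1)\theta}\ell,
$$
that is, $\sum_{i<k}\langle X\eta_i,\eta_i\rangle\le\frac{k-1}{\ell+\delta}$. Moreover $\langle Xe,e\rangle\le-\sigma$. We conclude by taking the trace on the span of $e,\eta_1,\dots,\eta_{k-1}$.
\end{proof}

A first consequence is the Lipschitz estimate that provides compactness below. Interior Lipschitz regularity for truncated Laplacians is also proved in \cite{Lip}.

\begin{lema}\label{lip}
If $|u|\le1$ and $-1\le\PP(D^2u)\le1$ in $B_1$, then $|\nabla u|\le C(k)$ a.e.\ in $B_{1/2}$.
\end{lema}

\begin{proof}
Let $\omega_0(d)=d-d^{3/2}$. On $(0,\frac18]$ we have $\omega_0(d)\ge d/2$, $0<\omega_0'\le1$ and $\omega_0''(d)=-\frac34d^{-1/2}$. Fix $x_0\in B_{1/2}$, put $z=-u$, and maximize
$$
z(x)-z(y)-K\omega_0(|x-y|)-128|x-x_0|^2\quad\text{on }\ \Sigma=\{|x-x_0|\le\tfrac18,\ |x-y|\le\tfrac18\},
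$$
where $K>32$. If the maximum is positive, it is attained in the interior of $\Sigma$, with $0<d<4/K$. The equation gives $\PP(-Y)\ge-1$ and $\PP(-X)\le1+256k$. By Lemma \ref{matrix} with $a=b=0$ and $\ell=k-1$, we get $\frac34Kd^{-1/2}\le2+256k$, which is false for large $K$. Hence $z(x_0)-z(y)\le K|x_0-y|$ for $y$ near $x_0$.
\end{proof}

\section{Gradient comparison for $\PP_k^+$}\label{secgrad}

We call \emph{profile} a function $\phi\ge0$ of class $C^2$ on an interval $[r_0,r_1]\subset(0,\infty)$ such that
\begin{equation}\label{ode}
\phi''+\frac{k-1}r\phi'+\phi^p=0
\end{equation}
and
\begin{equation}\label{ineq}
\phi'<0,\qquad\phi''>\frac{\phi'}r .
\end{equation}
If $\phi$ is a profile, so is every $\phi_\lambda$. The following is the central estimate of the paper.

\begin{prop}\label{grad}
Let $\Omega$ be $\R^N$ or a ball, and let $u$ be a bounded Lipschitz solution of \eqref{LE} in $\Omega$. Let $\phi$ be a profile and let $0<\lambda_0<\lambda_1$ satisfy
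$$\lambda_1\phi(r_1)\le\inf u,\qquad\sup u<\lambda_0\phi(r_0).$$
For $\lambda\in[\lambda_0,\lambda_1]$ put $z^\lambda=(\phi_\lambda)^{-1}\circ u$. Assume that $\Lip z^{\lambda_1}<1$. If $\Omega$ is a ball, assume also that $|\nabla z^\lambda|\le\theta<1$ a.e.\ in a fixed neighbourhood of $\partial\Omega$, for all $\lambda\in[\lambda_0,\lambda_1]$. Then $\Lip z^{\lambda_0}\le1$.
\end{prop}

\begin{proof}
We have $|\nabla z^\lambda|=|\nabla u|/q_\lambda(u)$, where $q_\lambda=|\phi_\lambda'|\circ(\phi_\lambda)^{-1}$. The function $(\lambda,t)\mapsto q_\lambda(t)$ is continuous and positive on $[\lambda_0,\lambda_1]\times[\inf u,\sup u]$.

We first make the profile strict. For $\tau<1$ close to $1$, replace $\phi$ by the solution of
\begin{equation}\label{odetau}
\phi''+\frac{k-1}{\tau r}\phi'+|\phi|^p=0
\end{equation}
with the same Cauchy data at $r_1$. It is defined in a neighbourhood of $[r_0,r_1]$, and it tends to the original profile in $C^2([r_0,r_1])$ as $\tau\to1$. Thus \eqref{ineq} and the hypotheses persist, with a slightly larger $\theta$, and it suffices to prove the conclusion for the new $\phi$. Note that each $\phi_\lambda$ solves \eqref{odetau}.

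The function $L(\lambda)=\Lip z^\lambda$ is continuous and $L(\lambda_1)<1$. It is therefore enough to show that $L$ takes no value in $(1,1/\tau)$. Suppose that $1<L(\lambda)<1/\tau$, and write $z=z^\lambda$. Then
$$\sup_{x,y\in\Omega}\big(z(x)-z(y)-|x-y|\big)>0 .$$
We may assume that this supremum is attained at two distinct points of $\Omega$. If $\Omega$ is a ball, it is attained in $\overline\Omega\times\overline\Omega$. Neither point lies on $\partial\Omega$, since moving such a point towards the other would increase the value. If $\Omega=\R^N$, maximizing pairs $(x_n,y_n)$ stay at bounded distance, and we replace $u$ by a locally uniform limit of $u(\cdot+y_n)$. This limit is a solution, and neither the Lipschitz constant of $z$ nor the supremum has increased.

Apply the theorem on sums with $\omega(d)=d$ and $\chi=0$. Let $a$ and $b$ be the values of $\phi_\lambda''/|\phi_\lambda'|$ at $z(y)$ and $z(x)$. Since $u=\phi_\lambda(z)$ and $\phi_\lambda$ is decreasing, we can use the subsolution inequality at $y$ and the supersolution inequality at $x$. After division by $|\phi_\lambda'|$, and by \eqref{odetau}, they read
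$$
\PP(a\,e\otimes e-Y)\ge a-\frac{k-1}{\tau z(y)},\qquad\PP(b\,e\otimes e-X)\le b-\frac{k-1}{\tau z(x)}.
$$
By \eqref{ineq}, $a\ge-1/(\tau z(y))$. Lemma \ref{matrix} with $\ell=\tau z(y)$ gives $\tau z(x)\ge\tau z(y)+\delta$, where $\delta$ is arbitrarily close to $|x-y|$. Hence $L(\lambda)\ge1/\tau$, a contradiction.
\end{proof}

\subsection{Solutions that attain their maximum}
For a nonnegative solution of \eqref{ode},
$$
(r^{k-1}\phi')'=-r^{k-1}\phi^p,\qquad\big(r^k(\phi''-\phi'/r)\big)'=-p\,r^k\phi^{p-1}\phi' .
$$
So the inequalities \eqref{ineq} propagate to the right, up to and including the first zero of $\phi$.

Let $U$ be the solution of \eqref{ode} with $U(0)=1$ and $U'(0)=0$; we also write $U(x)$ for $U(|x|)$. The same identities show that $U$ satisfies \eqref{ineq} for $r>0$, up to its first zero. Consequently $U$ solves \eqref{LE} there. It is classical that $U$ has a zero if, and only if, $(k-2)p<k+2$, and that
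\begin{equation}\label{bubble}
U(r)=\Big(1+\frac{r^2}{k(k-2)}\Big)^{-\frac{k-2}2}\qquad\text{if }(k-2)p=k+2 .
\end{equation}

\begin{prop}\label{max}
Let $(k-2)p\le k+2$ and let $u$ solve \eqref{LE} in $\R^N$, with $u\le u(0)=1$. Then $(k-2)p=k+2$ and $u=U$.
\end{prop}

\begin{proof}
The function $u$ is positive, and it is globally Lipschitz by Lemma \ref{lip}. Fix $\lambda_0>1$, and let $r_0>0$ be so small that $\lambda_0U(r_0)>1$. We claim that
\begin{equation}\label{claim}
\Lip\big((U_{\lambda_0})^{-1}\circ u\big)\le1 .
\end{equation}
Proposition \ref{grad} applies to every profile with $\phi(r_0)=U(r_0)$ and $\phi(r_1)=0$, because $\min|\phi_\lambda'|\to\infty$ as $\lambda\to\infty$. In the subcritical case $U$ itself is such a profile, and \eqref{claim} follows.

In the critical case, let $\phi$ solve \eqref{ode} with $\phi(r_0)=U(r_0)$ and $\phi'(r_0)=U'(r_0)+\eps$. For small $\eps>0$, \eqref{ineq} holds at $r_0$. The function $v(t)=e^{(k-2)t/2}\phi(e^t)$ solves an autonomous equation with conserved energy
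$$H=\frac12\dot v^2-\frac{(k-2)^2}8v^2+\frac{|v|^{p+1}}{p+1}.$$
For $U$ we have $H=0$, and $\dot v(\log r_0)>0$ if $r_0$ is small. So $H>0$ for $\phi$. The positive level sets of $H$ are closed curves that contain no equilibrium and cross $\{v=0\}$. Hence $\phi$ has a first zero $r_1$ and is a profile on $[r_0,r_1]$. Thus $(\phi_{\lambda_0})^{-1}\circ u$ is $1$-Lipschitz, and letting $\eps\to0$ gives \eqref{claim}.

Letting $\lambda_0\to1$ in \eqref{claim}, we find $U^{-1}(u(x))\le|x|$. So $u\ge U$ in the ball $B$ whose radius is the first zero of $U$, with $B=\R^N$ in the critical case. The function $u-U$ is superharmonic in $B$ on every plane through the origin, and it vanishes at the origin. By Lemma \ref{planes}, $u=U$ in $B$. Since $u>0$, the function $U$ has no zero.
\end{proof}

\section{Liouville-type results for $\PP_k^+$}\label{secliou}

To apply Proposition \ref{max} to arbitrary solutions we use a variant of the doubling lemma of \cite{PQS}.

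\begin{lema}\label{select}
Let $b>0$, and let $u_j\ge0$ be continuous in $\overline B_1$ with $\sup_{B_{1/2}}u_j\to\infty$. Then for large $j$ there are balls $B_{2\delta_j}(x_j)\subset B_1$ such that, with $\lambda_j=u_j(x_j)$,
$$\delta_j\lambda_j^b\to\infty,\qquad u_j\le(1+o(1))\lambda_j\quad\text{in }B_{2\delta_j}(x_j).$$
\end{lema}

\begin{proof}
Let $x_j$ maximize $(1-|x|)u_j^b$, and let $A_j\to\infty$ be the maximum. Take $\delta_j=(1-|x_j|)A_j^{-1/2}$. Then $\delta_j\lambda_j^b=A_j^{1/2}$, and $u_j^b\le\lambda_j^b/(1-2A_j^{-1/2})$ in $B_{2\delta_j}(x_j)$.
\end{proof}

\subsection{The subcritical case}

\begin{teo}[\textbf{Liouville}]\label{sub}
Let $2\le k<N$ and $p>1$. Equation \eqref{LE} has a nontrivial solution in $\R^N$ if, and only if, $(k-2)p\ge k+2$. If $(k-2)p<k+2$, every solution in an open set $\Omega\ne\R^N$ satisfies
$$u(x)\le C(N,k,p)\,\dist(x,\partial\Omega)^{-\frac2{p-1}}.$$
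\end{teo}

\begin{proof}
If $(k-2)p\ge k+2$, then $U$ is a positive entire solution. Let $(k-2)p<k+2$. By scaling, both remaining statements follow from a uniform bound on $u(0)$ for solutions in $B_1$ that are continuous in $\overline B_1$.

Suppose that $u_j(0)\to\infty$ for a sequence of such solutions, and apply Lemma \ref{select} with $b=\frac{p-1}2$. By Lemma \ref{lip}, a subsequence of $\lambda_j^{-1}u_j(x_j+\lambda_j^{-b}x)$ converges locally uniformly to an entire solution with $u\le u(0)=1$. This contradicts Proposition \ref{max}.
\end{proof}

\subsection{The critical case}
In this subsection $k\ge3$ and $p=\frac{k+2}{k-2}$. We set
$$\alpha=k-2,\qquad\Phi(x)=|x|^{-\alpha},\qquad c_0=(k(k-2))^{\alpha/2}.$$
Thus $p-1=4/\alpha$ and $\PP(D^2\Phi)=0$ for $x\ne0$. Also $U\le c_0\Phi$, and $U/\Phi\to c_0$ at infinity.

\begin{teo}[\textbf{Classification}]\label{crit}
Let $3\le k<N$ and $p=\frac{k+2}{k-2}$. The nontrivial solutions of \eqref{LE} in $\R^N$ are exactly the functions $U_\lambda(x-x_0)$, with $\lambda>0$, $x_0\in\R^N$ and $U$ given by \eqref{bubble}.
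\end{teo}

By Proposition \ref{max}, we have to show that every solution attains its maximum. We shall see that a solution which is close to $U$ on a large ball remains comparable with $U$ on much larger balls. This requires two lemmas on functions close to the fundamental solution $\Phi$.

\begin{lema}\label{annulus}
There are $\eps_0,K>0$ with the following property. If $0<\eps\le\eps_0$ and
$$|v-\Phi|\le\eps,\qquad-\eps\le\PP(D^2v)\le\eps\qquad\text{in }\{\tfrac12<|x|<2\},$$
then $|\nabla(v^{-1/\alpha})|\le1+K\eps$ a.e.\ in $\{\frac78<|x|<\frac98\}$.
\end{lema}

\begin{proof}
The constants $C_0$ and $C$ below do not depend on $K$ or $\eps$. We take $K\ge1$ large and then $K\eps_0$ small. The function $z=v^{-1/\alpha}$ satisfies $\big|z-|x|\big|\le C_0\eps$ and, in the viscosity sense,
$$\Big|\PP\Big(\frac{k-1}z\nabla z\otimes\nabla z-D^2z\Big)\Big|\le C\eps .$$
Let $\frac78<|x_0|<\frac98$. With $\omega_0$ and $\Sigma$ as in Lemma \ref{lip}, maximize on $\Sigma$ the function
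$$z(x)-z(y)-|x-y|-K\eps\,\omega_0(|x-y|)-128C_0\eps|x-x_0|^2 .$$
It suffices to show that the maximum is not positive. Suppose that it is. Since $z(x)-z(y)\le|x-y|+2C_0\eps$, it is attained in the interior of $\Sigma$, with $0<d<4C_0/K$. Put
$$q=1+K\eps\,\omega_0'(d),\qquad a=\frac{(k-1)q^2}{z(y)},\qquad b=\frac{(k-1)q^2}{z(x)}.$$
The equation gives $\PP(a\,e\otimes e-Y)\ge-C\eps$ and $\PP(b\,e\otimes e-X)\le C\eps$. Define $\ell$ by $(k-1)/\ell=a+C\eps$. Then
$$\ell+d/q\ge z(y)+d-CK\eps\ge z(x)-CK\eps,$$
and Lemma \ref{matrix} yields
$$\tfrac34K\eps\,d^{-1/2}\le C\eps+\frac{k-1}{\ell+d/q}-\frac{k-1}{z(x)}\le CK\eps .$$
As $d<4C_0/K$, this is impossible for large $K$.
\end{proof}

\begin{lema}\label{pole}
Let $\PP(D^2v)=0$ and $\Phi\le v\le2\Phi$ in $B_1\setminus\{0\}$, with $v\not\equiv\Phi$. Assume that $r^\alpha\min_{\partial B_r}v$ is nondecreasing in $r$. Then, as $x\to0$, either $v/\Phi\to c$ for some $c>1$, or $v-\Phi\to h_0$ for some $h_0\in(0,\infty)$.
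\end{lema}

\begin{proof}
Let $c\in[1,2]$ be the limit of $r^\alpha\min_{\partial B_r}v$ as $r\to0$. By Lemma \ref{lip}, the functions $r^\alpha v(r\,\cdot)$ are locally equicontinuous in $\R^N\setminus\{0\}$. Any limit as $r\to0$ is a solution that lies above $c\Phi$ and touches it on $\partial B_1$. By Lemma \ref{planes} it equals $c\Phi$. Hence $v/\Phi\to c$.

Suppose that $c=1$. By Lemma \ref{planes}, $h=v-\Phi$ is positive. Let $\tilde v$ be any positive solution in $\overline B_{1/2}\setminus\{0\}$ with $\tilde v/\Phi\to1$ at the origin. Then
\begin{equation}\label{comp}
|v-\tilde v|\le M:=\max_{\partial B_{1/2}}|v-\tilde v|\quad\text{in }B_{1/2}\setminus\{0\}.
\end{equation}
Indeed, $v\le(1+\eps)\tilde v+M$ on $\partial B_{1/2}$ and near the origin, hence in between, and the roles of $v$ and $\tilde v$ can be exchanged.

Taking $\tilde v=\Phi$ in \eqref{comp} shows that $h$ is bounded. Next take $\tilde v(x)=t^\alpha v(tQx)$, with $t\in[\frac12,1]$ and $Q$ orthogonal. Then $(v-\tilde v)(x)=h(x)-t^\alpha h(tQx)$. Since $v$ is locally Lipschitz, we obtain
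$$|h(x)-h(tQx)|\le C\big(1-t+|Q-I|\big)\quad\text{in }B_{1/2}\setminus\{0\}.$$
So the functions $h(r\,\cdot)$ are locally equicontinuous in $\R^N\setminus\{0\}$.

On each punctured plane through the origin, $h$ is bounded and superharmonic. Therefore $\min_{\partial B_r}h$ is nonincreasing in $r$, and it has a limit $h_0\in(0,\infty)$ as $r\to0$. Any limit of $h(r\,\cdot)$ is superharmonic on those planes and attains its minimum $h_0$. By Lemma \ref{planes} it is constant, so $h\to h_0$.
\end{proof}

\begin{prop}\label{neck}
Let $u_j$ be solutions of \eqref{LE} in $\R^N$ with $u_j(0)=1$ and $u_j\le1+o(1)$ in $B_{2\rho_j}$, where $\rho_j\to\infty$. Then $u_j<2U$ in $\overline B_{\rho_j}$ for large $j$.
\end{prop}

\begin{proof}
By Lemma \ref{lip} and Proposition \ref{max}, $u_j\to U$ locally uniformly. Suppose that the statement fails along a subsequence. Let $R_j\le\rho_j$ be the least radius such that $u_j=2U$ somewhere on $\partial B_{R_j}$. Then $R_j\to\infty$. The functions $v_j(x)=c_0^{-1}R_j^\alpha u_j(R_jx)$ satisfy
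$$
\PP(D^2v_j)+\eps_jv_j^p=0,\qquad\eps_j=c_0^{4/\alpha}R_j^{-2}.
$$
Moreover $v_j\le2\Phi$ in $\overline B_1\setminus\{0\}$, and $v_j\le2R_j^\alpha/c_0$ in $B_2$.

\medskip\noindent
\textbf{1.- The $v_j$ are uniformly bounded near $\partial B_1$.} Fix $\xi\in\partial B_1$ and a small $r>0$. Let $\bar x$ maximize $(r-|x-\xi|)^\alpha v_j(x)$ in $\overline B_r(\xi)$, and put
$$m=v_j(\bar x),\qquad d=r-|\bar x-\xi|,\qquad t=\min\big\{d/2,\ (\eps_jm^{p-1})^{-1/2}\big\}.$$
Then $v_j\le2^\alpha m$ in $B_t(\bar x)$. Lemma \ref{lip}, applied to a fixed multiple of $v_j(\bar x+t\,\cdot)/m$, gives $v_j\ge m/2$ in $\overline B_{c_1t}(\bar x)$ for some $c_1=c_1(k)\in(0,1)$. By Lemma \ref{planes}(c),
$$2\ge v_j(\xi)\ge\frac m2\Big(\frac{c_1t}r\Big)^\alpha,\qquad\text{so that}\qquad mt^\alpha\le C(k)\,r^\alpha .$$
If $t<d/2$, then $mt^\alpha=R_j^\alpha/(c_0^2m)\ge1/(2c_0)$, which is impossible once $r=r(k)$ is small. Hence $t=d/2$ and $md^\alpha\le Cr^\alpha$. By the choice of $\bar x$, $v_j\le C$ in $B_{r/2}(\xi)$.

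\medskip\noindent
\textbf{2.- A strict gradient bound near a sphere.} By Step 1 and Lemma \ref{lip}, a subsequence of $v_j$ converges locally uniformly in $\overline B_1\setminus\{0\}$. The limit $v$ solves $\PP(D^2v)=0$, satisfies $v\le2\Phi$, and equals $2$ at some point of $\partial B_1$.

By Lemma \ref{planes}(c), $r^\alpha\min_{\partial B_r}v_j$ is nondecreasing in $r$, and the same then holds for $v$. At $r=R/R_j$ this quantity tends to $R^\alpha U(R)/c_0$, for each fixed $R$. Letting $R\to\infty$, we get $v\ge\Phi$. So Lemma \ref{pole} applies to $v$.

We claim that there are $r\in(0,\frac12)$ and $\theta<1$ such that, for large $j$,
\begin{equation}\label{strict}
|\nabla(v_j^{-1/\alpha})|\le\theta\quad\text{a.e.\ in }\{\tfrac78r<|x|<\tfrac98r\}.
\end{equation}
Suppose first that $v/\Phi\to c>1$. Given a small $\eps$, Lemma \ref{annulus} applies to $c^{-1}r^\alpha v_j(r\,\cdot)$ if $r$ is small and then $j$ is large. It gives \eqref{strict} with $\theta=c^{-1/\alpha}(1+K\eps)$.

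Suppose next that $v-\Phi\to h_0>0$. Given $\eta>0$, Lemma \ref{annulus} applies to $r^\alpha(v_j(r\,\cdot)-h_0)$ with $\eps=\eta r^\alpha$, again if $r$ is small and then $j$ is large. In the annulus of \eqref{strict} we have $v_j\le Cr^{-\alpha}$, and so
$$
|\nabla(v_j^{-1/\alpha})|=\Big(1-\frac{h_0}{v_j}\Big)^{1+\frac1\alpha}\big|\nabla\big((v_j-h_0)^{-1/\alpha}\big)\big|\le\Big(1-\frac{h_0r^\alpha}C\Big)(1+K\eta r^\alpha).
$$
The choice $\eta=h_0/(CK)$ proves \eqref{strict}.

\medskip\noindent
\textbf{3.- Conclusion.} Fix a large $j$ and let $\Omega=B_{rR_j}$. By \eqref{strict}, the function $\zeta=(c_0/u_j)^{1/\alpha}$ satisfies $|\nabla\zeta|\le\theta$ near $\partial\Omega$. There $u_j\le2U$ is as small as we wish. In particular $M=\max_{\overline\Omega}u_j\ge1$ is attained at a point $x_0\in\Omega$. From \eqref{bubble} we compute, for $z^\lambda=(U_\lambda)^{-1}\circ u_j$,
\begin{equation}\label{zlambda}
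|\nabla z^\lambda|=\lambda^{-1/\alpha}\big(1-(u_j/\lambda)^{2/\alpha}\big)^{-1/2}|\nabla\zeta|\qquad\text{where }u_j<\lambda .
\end{equation}
Thus $|\nabla z^\lambda|\le\frac{1+\theta}2$ near $\partial\Omega$ for all $\lambda\ge M$, and $\Lip z^\lambda<1$ in $\Omega$ for large $\lambda$.

We apply Proposition \ref{grad}, taking as profile the restriction of $U$ to a long enough interval. It shows that $z^\lambda$ is $1$-Lipschitz in $\Omega$ for every $\lambda>M$. Letting $\lambda\to M$, we obtain $u_j\ge U_M(\cdot-x_0)$ in $\Omega$, with equality at $x_0$. By Lemma \ref{planes}, equality holds throughout $\Omega$. Then $z^M=|x-x_0|$, which contradicts the bound $|\nabla z^M|\le\frac{1+\theta}2$ near $\partial\Omega$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{crit}}]
Let $u$ be a positive solution. By Lemma \ref{planes}(c), there is $c>0$ such that $u\ge cj^{-\alpha}$ in $B_j$ for every $j\ge1$.

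Suppose that $u$ is unbounded, and apply Lemma \ref{select} to the functions $u(j\,\cdot)$ with $b=1/\alpha$. We obtain balls $B_{2j\delta_j}(x_j)\subset B_j$ on which $u\le(1+o(1))\lambda_j$, where $\lambda_j=u(x_j)$ and $\delta_j^\alpha\lambda_j\to\infty$. Proposition \ref{neck} applies to
\begin{equation}\label{resc}
u_j(x)=\lambda_j^{-1}u\big(x_j+\lambda_j^{-2/\alpha}x\big)
\end{equation}
with $\rho_j=j\delta_j\lambda_j^{2/\alpha}$. On $\partial B_{j\delta_j}(x_j)$ it gives
$$cj^{-\alpha}\le u\le2c_0\lambda_j\rho_j^{-\alpha}=\frac{2c_0}{\delta_j^\alpha\lambda_j}\,j^{-\alpha},$$
which is false for large $j$.

So $u$ is bounded. Choose now $x_j$ with $\lambda_j=u(x_j)\to\sup u$, and define $u_j$ by \eqref{resc}. Proposition \ref{neck} applies with any sequence $\rho_j\to\infty$, and hence $u_j<2U$ in all of $\R^N$ for some $j$. Therefore $u$ tends to zero at infinity and attains its maximum. Proposition \ref{max} concludes the proof.
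\end{proof}

\section{On the fractional operators}\label{secfrac}

In this section solutions are bounded and continuous in $\R^N$. Viscosity inequalities are understood as in \cite[Definition 2.1]{BGT}: the integrals are computed on the test function for $|z|<\delta$, and on the solution for $|z|\ge\delta$. With our normalization, for a function $g$ of one variable and a vector $\nu$,
\begin{equation}\label{ridge}
\JJ_V\big[g(\langle\cdot,\nu\rangle)\big](x)=-|\pi_V\nu|^{2s}\,\big((-\Delta_\R)^sg\big)(\langle x,\nu\rangle).
\end{equation}

\subsection{H\"older estimates}
We use coupling by reflection \cite{LR}. The usual mirror gives no gain when the maximizing subspace is parallel to it, so we tilt the mirror slightly.

\begin{teo}\label{holder}
Let $1\le k\le N$, $\frac12<s_0\le s<1$ and $0<\gamma<2s_0-1$. Let $\mathcal L$ be any of $\I_k^\pm$, $\JJ_k^\pm$. If $|u|\le1$ in $\R^N$ and $-1\le\mathcal Lu\le1$ in $B_1$, then
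$$|u(x)-u(y)|\le C(N,s_0,\gamma)\,|x-y|^\gamma\qquad\forall\,x,y\in B_{1/2}.$$
\end{teo}

\begin{proof}
Replacing $u$ by $-u$ if necessary, we consider the maximal operators. Let $w(x)=|x|^\gamma$ and let $e$ be a unit vector. The function $(s,\nu)\mapsto\I_\nu w(e)$ extends continuously to $[s_0,1]\times\mathbb S^{N-1}$, with value $\langle D^2w(e)\nu,\nu\rangle$ at $s=1$. It is negative for $\nu=e$, since $|t|^\gamma$ is strictly $s$-superharmonic in $\R\setminus\{0\}$ when $0<\gamma<2s-1$ \cite[Lemma 3.6]{BGT}. So there are $c>0$ and $\vartheta\in(0,\frac\pi2)$, independent of $s$ and $e$, such that $\I_\nu w(e)\le-c$ whenever the angle between $\nu$ and $e$ is at most $\vartheta$.

Fix a smooth $\chi\ge0$ with $\chi=0$ in $B_{1/2}$ and $\chi=2$ outside $B_{3/4}$. Suppose that
$$u(x)-u(y)-L\,w(x-y)-\chi(x)$$
is positive somewhere in $\R^{2N}$. For large $L$, its global maximum is then attained at points $x,y\in B_1$ with $0<d=|x-y|<\frac14$. Let $e=(x-y)/d$.

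Let $\mathcal L=\JJ_k^+$. For small $\delta$, let $V$ realize the subsolution inequality at $x$. Rotating $e$ towards $V$, we find a unit vector $\nu$ within angle $\vartheta$ of $e$ such that $|\pi_V\nu|\ge\sin\vartheta$. Let $Q=I-2\nu\otimes\nu$, and use the subspace $QV$ in the supersolution inequality at $y$. By maximality,
$$
[u(x+z)-u(x)]-[u(y+Qz)-u(y)]\le L\big[w(de+2\langle z,\nu\rangle\nu)-w(de)\big]+\chi(x+z)-\chi(x).
$$
Subtract the two viscosity inequalities and use \eqref{ridge}. The integrals over $|z|<\delta$ are $o(1)$ as $\delta\to0$, uniformly in $V$. Hence
$$
-2\le L\,|2\pi_V\nu|^{2s}d^{\gamma-2s}\,\I_\nu w(e)+\JJ_V\chi(x)+o(1)\le-cL\sin^2\vartheta+C+o(1).
$$
This bounds $L$, and the estimate follows.

For $\I_k^+$ we reflect the maximizing frame $\{\xi_i\}$ in the same way. If $V$ is its span, then $\sum_i|\langle\xi_i,\nu\rangle|^{2s}\ge|\pi_V\nu|^{2s}$, and the rest is unchanged.
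\end{proof}

\begin{remark}\label{sharp}
For $k<N$ neither threshold can be improved. Let $g$ be continuous and $s$-superharmonic in $\R$. By \eqref{ridge}, and since there is a subspace $V\perp e_N$, the function $u=g(x_N)$ solves $\I_k^+u=\JJ_k^+u=0$. According as $s>\frac12$, $s=\frac12$ or $s<\frac12$, take for $g$
$$-|t|^{2s-1},\qquad\min\Big\{1,\frac{\log(2/|t|)}{\log(2/\eps)}\Big\},\qquad\min\big\{1,(\eps/|t|)^{1-2s}\big\}.$$
Replacing $g$ by $\max\{g,g(2)\}$ makes $u$ bounded, and changes the operator in $B_1$ by a bounded amount. The first example excludes exponents larger than $2s-1$. As $\eps\to0$, the other two exclude any uniform modulus of continuity.
\end{remark}

\subsection{Liouville-type result for $\JJ_k^+$}
Let $k\ge2$, $p_s=\frac{k+2s}{k-2s}$ and
$$W(x)=c_{k,s}(1+|x|^2)^{-\frac{k-2s}2},$$
with the constant chosen so that $(-\Delta)^sW=W^{p_s}$ in $\R^k$. By scaling, in $\R^N$ we have
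\begin{equation}\label{JW}
\JJ_VW(x)=-(1+\varrho^2)^s\,W^{p_s}(x),\qquad\varrho=\dist(0,x+V).
\end{equation}
Thus $W$ solves \eqref{FLE} with $p=p_s$, and the maximizing planes are those through the origin.

\begin{teo}\label{limit}
Let $3\le k<N$, and let $p^*(s)$ be the infimum of the exponents $p>1$ for which \eqref{FLE} has a bounded positive solution. Then $p^*(s)\le p_s$ and
$$\lim_{s\to1^-}p^*(s)=\frac{k+2}{k-2}.$$
\end{teo}

\begin{proof}
The upper bound is given by $W$. By \cite[Theorem 5.3]{BGT}, there are no positive supersolutions for $p\le\frac k{k-2s}$. So, if the limit fails, there are bounded positive solutions $u_j$ with $s_j\to1$ and $p_j\to p\in[\frac k{k-2},\frac{k+2}{k-2})$. After scaling and translating, $\sup u_j=1$ and $u_j(0)\ge\frac12$.

By Theorem \ref{holder}, a subsequence converges locally uniformly to some $u\not\equiv0$. For fixed $\delta$, the integrals of $u_j$ over $|z|\ge\delta$ are $O(1-s_j)$. The integrals of a smooth test function $\varphi$ over $|z|<\delta$ tend to $\operatorname{tr}(D^2\varphi|_V)$. Both statements are uniform in $V$ and locally uniform in $x$. Hence $u$ solves \eqref{LE} in $\R^N$, against Theorem \ref{sub}.
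\end{proof}

\subsection{Nonradial solutions at the critical exponent}
We now show that Theorem \ref{crit} does not extend to all the operators $\JJ_k^+$.

\begin{teo}[\textbf{Symmetry breaking}]\label{breaking}
Let $2\le k<N$ and $m\ge1$. There is $s_m\in(\frac12,1)$ with the following property. Let $\frac12<s<s_m$ and $p=p_s$, and let $S$ be a union of $m$ hyperplanes through the origin. Then \eqref{FLE} has a positive H\"older continuous solution $u\le W$ such that $u=W$ on $S$, and $u<W$ in $B_r\setminus S$ for some $r>0$.
\end{teo}

The origin is the only maximum point of $u$, so $u$ is not radial about any point. Moreover $S$ can be recovered from $u$. Hence noncongruent arrangements of hyperplanes give solutions that are not related by isometries and scaling.

The function $W\mathbf 1_S$ is a subsolution, because $S$ is a union of maximizing planes. We shall construct a supersolution by lowering $W$ away from $S$. This is possible because $W$ is unstable, a fact that we use in the following form.

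\begin{lema}\label{psi}
There are a radial function $0\le\psi\in C_c^\infty(\R^N)$ with $\psi(0)>0$, and constants $\eps_0,\varrho_0>0$, such that
$$\JJ_V\psi(x)+p_sW^{p_s-1}(x)\psi(x)\ge\eps_0$$
whenever $|s-\frac12|\le\eps_0$, $x\in\supp\psi$ and $\dist(0,x+V)\le\varrho_0$.
\end{lema}

\begin{proof}
By continuity and compactness, it suffices to obtain strict positivity for $s=\frac12$ and planes through the origin. So we work in $\R^k$, with $p=p_{1/2}$.

The quadratic form of $(-\Delta)^{1/2}-pW^{p-1}$ takes the value $(1-p)\int W^{p+1}<0$ at $W\in\dot H^{1/2}(\R^k)$. Hence its first Dirichlet eigenvalue $-\mu$ in a large ball is negative. The positive radial eigenfunction $\psi_0$, extended by zero, satisfies $(-\Delta)^{1/2}\psi_0\le(pW^{p-1}-\mu)\psi_0$ in the sense of distributions in $\R^k$. A radial mollification $\psi$ at a small scale then satisfies
$$(-\Delta)^{1/2}\psi\le(pW^{p-1}-\mu/2)\psi .$$
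This gives strict positivity where $\psi>0$. Where $\psi=0$ it follows from $\psi\ge0$ and $\psi\not\equiv0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{breaking}}]
Let $\nu_1,\dots,\nu_m$ be unit normals of the hyperplanes. For a small $\kappa>0$, and $0<2s-1\le\kappa^2$, define
$$G(x)=\prod_{i=1}^m|\langle x,\nu_i\rangle|^\kappa,\qquad\Psi=G\psi .$$

\noindent
\textbf{1.- Estimates for $\Psi$.} Fix $x\in\supp\psi\setminus S$ and a subspace $V$. Put
\begin{equation}\label{defg}
\xi_i=\frac{\pi_V\nu_i}{\langle x,\nu_i\rangle},\quad g(z)=\prod_i|1+\langle\xi_i,z\rangle|^\kappa,\quad T=\max_i|\xi_i|,\quad A=\prod_i(1+|\xi_i|)^\kappa .
\end{equation}
For $z\in V$ we have $\Psi(x+z)=G(x)g(z)\psi(x+z)$. Therefore
\begin{equation}\label{split}
\frac{\JJ_V\Psi(x)}{G(x)}=\psi(x)\,\JJ_Vg(0)+A\big(\JJ_V\psi(x)+E\big),
\end{equation}
where
\begin{equation}\label{defE}
E=C_{k,s}\,\mathrm{P.V.}\!\int_V\big(\psi(x+z)-\psi(x)\big)\Big(\frac{g(z)}A-1\Big)\frac{dz}{|z|^{k+2s}} .
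\end{equation}
By Lemma \ref{app} in the Appendix, $\JJ_Vg(0)\ge c\kappa^2T^{2s}$ and $|E|\le C\kappa$. Since $G(x)A\le(1+|x|)^{m\kappa}$, it follows that
\begin{equation}\label{rough}
\JJ_V\Psi(x)\ge-C\qquad\text{for every }V.
\end{equation}
If $\dist(0,x+V)\le\varrho_0$, then \eqref{split} and Lemma \ref{psi} give
$$
\frac{\JJ_V\Psi+pW^{p-1}\Psi}G\ge\psi\,\big(c\kappa^2T^{2s}-C(A-1)\big)+A(\eps_0-C\kappa).
$$
Here $1\le A\le(1+T)^{m\kappa}$. If $T\le\kappa^{-6}$, then $A-1=O(\kappa|\log\kappa|)$. If $T\ge\kappa^{-6}$, then $c\kappa^2T^{2s}\ge cT^{2/3}\ge CA$ for small $\kappa$. So we can fix $\kappa=\kappa(N,k,m)$ such that
\begin{equation}\label{fine}
\JJ_V\Psi+pW^{p-1}\Psi\ge\tfrac{\eps_0}2\,G\quad\text{at }x,\qquad\text{if }\dist(0,x+V)\le\varrho_0 .
\end{equation}
We set $s_m=(1+\kappa^2)/2$.

\medskip\noindent
\textbf{2.- Sub- and supersolutions.} For small $\eta>0$ the function $\overline u=W-\eta\Psi$ is positive, and
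$$\overline u^{\,p}\le W^p-\eta\,pW^{p-1}\Psi+C\eta^2\Psi^2 .$$
Let $x\in\supp\psi\setminus S$, so that $\overline u$ is smooth near $x$. By \eqref{JW}, \eqref{rough} and \eqref{fine}, at $x$ we have
$$
\JJ_V\overline u+\overline u^{\,p}\le
\begin{cases}
-\eta\,G\,(\frac{\eps_0}2-C\eta)&\text{if }\dist(0,x+V)\le\varrho_0,\\[2pt]
-\big((1+\varrho_0^2)^s-1\big)W^p+C\eta&\text{otherwise.}
\end{cases}
$$
Both quantities are negative for small $\eta$, as $\supp\psi$ is compact. At all other points $\overline u$ touches $W$ from below, so it inherits the supersolution inequality from $W$. Thus $\overline u$ is a supersolution of \eqref{FLE}.

The function $\underline u=W\mathbf 1_S\le\overline u$ is an upper semicontinuous subsolution. Outside $S$ this is clear, since there $\underline u$ attains its minimum $0$. At $x\in S$, since $k\le N-1$, we can choose a $k$-dimensional subspace $V\subset S$ containing $x$ and use \eqref{JW}.

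\medskip\noindent
\textbf{3.- Iteration.} The operator $\JJ_k^+$ is a supremum of translation invariant L\'evy operators. So, for bounded and uniformly continuous $f$, the equation $v-\JJ_k^+v=f$ in $\R^N$ satisfies the comparison principle for bounded semicontinuous sub- and supersolutions (see \cite{BI}). By Perron's method it has a bounded continuous solution. Let $u_0=\overline u$ and
$$u_{n+1}-\JJ_k^+u_{n+1}=u_n+u_n^p .$$
By induction, $\underline u\le u_{n+1}\le u_n\le\overline u$, and the $u_n$ are uniformly H\"older continuous by Theorem \ref{holder}. Hence they converge locally uniformly to a solution $u$ of \eqref{FLE} with $\underline u\le u\le\overline u$.

If $u(x)=0$ at some point, the supersolution inequality forces $u$ to vanish on every plane through $x$, which is false. So $u>0$. The remaining properties follow from $\underline u\le u\le\overline u$ and $\psi(0)>0$.
\end{proof}

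\section{Appendix}

We prove the two estimates used in Step 1 of the last proof.

\begin{lema}\label{app}
Let $g$, $T$, $A$ and $E$ be as in \eqref{defg} and \eqref{defE}, with arbitrary vectors $\xi_i\in V$. There are $c,C,\kappa_0>0$, depending only on $k$, $m$ and $\psi$, such that for $0<\kappa\le\kappa_0$ and $0\le2s-1\le\kappa^2$,
$$\JJ_Vg(0)\ge c\kappa^2T^{2s},\qquad|E|\le C\kappa .$$
\end{lema}

\begin{proof}
For the first estimate we may assume, by scaling, that $T=|\xi_1|=1$. Let $\ell(z)=\sum_i\log|1+\langle\xi_i,z\rangle|$, and write
$$g-1=\kappa\ell+(e^{\kappa\ell}-1-\kappa\ell).$$
By \eqref{ridge},
$$\JJ_V\ell(0)=C_{1,s}\sum_i|\xi_i|^{2s}\int_0^\infty\frac{\log|1-t^2|}{t^{1+2s}}\,dt=O(2s-1),$$
because the integral is smooth in $s$ and vanishes at $s=\frac12$. The term $e^{\kappa\ell}-1-\kappa\ell$ is nonnegative, and it is at least $\kappa^2/4$ where $\ell\le-1$. This happens on the set
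$$\{z\in V:\ |z|<2,\ |1+\langle\xi_1,z\rangle|<3^{-m}\},$$
whose measure is a positive constant. Hence $\JJ_Vg(0)\ge2c\kappa^2-C\kappa^3\ge c\kappa^2$.

For the second estimate write $\hat g=g/A=\prod_ig_i$, where
$$g_i(z)=|a_i+\langle b_i,z\rangle|^\kappa,\qquad a_i>0,\quad a_i+|b_i|=1 .$$
We split
$$\psi(x+z)-\psi(x)=\langle\nabla\psi(x),z\rangle\mathbf 1_{\{|z|<1\}}+O(\min\{|z|^2,1\}).$$
Since $\hat g\le(1+|z|)^{m\kappa}$, we have
$$|\hat g(z)-1|\le\kappa(1+|z|)^{m\kappa}\sum_i\big|\log|a_i+\langle b_i,z\rangle|\big| .$$
The mean of the last sum over $\{z\in V:r<|z|<2r\}$ is at most $C(1+|\log r|)$, because $a_i+|b_i|r$ lies between $1$ and $r$. Summing over dyadic $r$, we see that the remainder $O(\min\{|z|^2,1\})$ contributes $O(\kappa)$ to $E$.

The linear term is odd, and $g_i\le1$ for $|z|<1$. So its contribution is at most
$$C\sum_i\int_{V\cap B_1}|g_i(z)-g_i(-z)|\,|z|^{1-k-2s}\,dz .$$
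We use polar coordinates $z=r\theta$ and put $\beta=|\langle b_i,\theta\rangle|\le1$. The radial integral vanishes if $\beta=0$. Otherwise, the substitution $t=\beta r/a_i$ bounds it by
$$
a_i^{\kappa-(2s-1)}\beta^{2s-1}\int_0^\infty\big||1+t|^\kappa-|1-t|^\kappa\big|\,t^{-2s}\,dt\le C\kappa,
$$
where we used $a_i\le1$ and $2s-1\le\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews, J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE 6 (2013).

\bibitem{BQ} D. Bakry, Z. Qian, \emph{Some new results on eigenvectors via dimension, diameter, and Ricci curvature}, Adv. Math. 155 (2000).

\bibitem{BI} G. Barles, C. Imbert, \emph{Second-order elliptic integro-differential equations: viscosity solutions' theory revisited}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{BGL} I. Birindelli, G. Galise, F. Leoni, \emph{Liouville theorems for a family of very degenerate elliptic nonlinear operators}, Nonlinear Anal. 161 (2017); arXiv:1705.05346.

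\bibitem{BGS} I. Birindelli, G. Galise, D. Schiera, \emph{Maximum principles and related problems for a class of nonlocal extremal operators}, Ann. Mat. Pura Appl. 201 (2022).

\bibitem{BGT} I. Birindelli, G. Galise, E. Topp, \emph{Fractional truncated Laplacians: representation formula, fundamental solutions and applications}, arXiv:2010.02707.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{DFGQ} W. Dai, J. Fu, C. Gui, G. Qin, \emph{Optimal rigidity results for the $k$-Hessian equation of Lane--Emden type}, arXiv:2608.04422.

\bibitem{GS} B. Gidas, J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).

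\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{The restriction theorem for fully nonlinear subequations}, Ann. Inst. Fourier 64 (2014).

\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{Kr} P. Kr\"oger, \emph{On the spectral gap for compact manifolds}, J. Differential Geom. 36 (1992).

\bibitem{LZ} Y. Y. Li, L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).

\bibitem{LR} T. Lindvall, L. C. G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. 14 (1986).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

\bibitem{Z} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

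\bibitem{Lip} \emph{Interior Lipschitz estimates for a class of degenerate elliptic equations}, preprint, arXiv:2612.08925.

\end{thebibliography}

\end{document}
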